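\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\sump}{\sideset{}{'}\sum}

\begin{document}

\title{Goldbach gaps versus de Polignac's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that one of two statements is true: the gaps between consecutive Goldbach numbers are bounded, or every sufficiently large even number occurs infinitely often as a gap between consecutive primes. In the second statement the number of exceptions is at most an absolute constant. Benatar had obtained such an alternative with up to $N^{\kappa}$ exceptions below $N$, for primes that need not be consecutive, on the assumption that the primes have a level of distribution beyond $1/2$.
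\end{abstract}

\maketitle

\section{Introduction}

Write $p_1<p_2<\cdots$ for the elements of the set $\cP$ of primes, and $g_1<g_2<\cdots$ for the Goldbach numbers, meaning the even numbers which are sums of two primes. Goldbach's conjecture predicts that $g_{n+1}-g_n=2$ for all $n$. De Polignac's conjecture predicts that the set
\[
\cD^{*}=\{d : p_{n+1}-p_n=d \text{ for infinitely many } n\}
\]
contains every positive even number. We denote by $\cD\supset\cD^*$ the set of positive integers which are differences of two primes, consecutive or not, in infinitely many ways.

The parity problem prevents sieve methods from settling either conjecture, but one conjecture can be played against the other. Before bounded gaps between primes were known, Pintz \cite{Pintz0} showed that their absence would force $g_{n+1}-g_n\ll_\varepsilon g_n^{\varepsilon}$. Under the generalised Elliott--Halberstam conjecture, Polymath \cite{Poly} proved that either there are infinitely many twin primes or $g_{n+1}-g_n\le 4$ for large $n$. The work closest to ours is that of Benatar \cite[Theorem 1.1]{Ben}. He assumed that the primes have some level of distribution $\theta>1/2$, and deduced that either $g_{n+1}-g_n$ is bounded, or at most $N^{\kappa}$ even numbers up to $N$ lie outside $\cD$, for some $\kappa=\kappa(\theta)<1$ and all large $N$.

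We remove the hypothesis from Benatar's theorem, replace $N^\kappa$ by a constant, and make the primes consecutive.

\begin{theorem}\label{main}
There is an absolute constant $K$ for which at least one of the following is true.
\begin{itemize}
\item[(i)] The sequence $g_{n+1}-g_n$ is bounded.
\item[(ii)] At most $K$ positive even numbers lie outside $\cD^*$. In particular, de Polignac's conjecture holds for all sufficiently large even numbers.
\end{itemize}
\end{theorem}

This follows from an alternative which holds at each scale separately.

\begin{theorem}\label{local}
There are absolute constants $K$ and $C$ with the following property. Let $\cA$ be a finite set of more than $K$ positive even numbers, with largest element $D$. Then for every integer $N\ge N_0(\cA)$ at least one of the following is true.
\begin{itemize}
\item[(i)] Some Goldbach number $g$ satisfies $|g-N|\le CD$.
\item[(ii)] The interval $[N/4,3N/4]$ contains two consecutive primes whose difference lies in $\cA$.
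\end{itemize}
\end{theorem}

Much less is known about the two statements of Theorem \ref{main} individually. Pintz \cite{Pintz1} proved that $\cD^*$ has positive lower density. Li and Ma \cite[Theorem 1.3]{LiMa}, using a sieve of Merikoski \cite{Mer}, showed that it contains at least a third of the even numbers. On the Goldbach side, the Riemann hypothesis leads to $g_{n+1}-g_n\ll(\log g_n)^2$; see \cite{Pintz3} for a short proof. The ideal form of Theorem \ref{main} would have $K=0$. We do not prove this (see Remark \ref{limits}).

From \cite{Poly} and \cite{Ben} we take the idea of sifting the numbers $n+h$ and $N-n-h$ together, with $h$ running over a tuple $\cH$. Choose $n$ at random according to a Maynard--Tao weight \cite{May}. If the set $n+\cH$ contains a prime with probability greater than $1/2$, and the same is true of $N-n-\cH$, then there is a Goldbach number near $N$. The second moment method of \cite{Banks}, \cite{Pintz2} and \cite{Ben} gives probability $1/4$, and Merikoski's use of Chen's sieve \cite{Mer} improves the underlying constant slightly. Benatar doubles the probability by using two \emph{large} sets of shifts with no element of $\cD$ among the differences between them. A thin infinite set of exceptions, such as the powers of two, contains no such configuration. That argument therefore cannot give a finite exceptional set.

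We use stars instead. Suppose that $V$ is a large set of exceptional differences, and consider many roots $n+u$, each with its own leaves $n+u+v$, $v\in V$. A root and one of its leaves are never prime together. Tilt the measure by a Selberg weight of level almost $N^{1/2}$ at one root. That root is then prime with probability about $1/4$, and we show that one of its leaves is prime with probability a little above $1/4$. The two events are disjoint, so their union has probability above $1/2$. Finally, the average of the tilts over all the roots is nearly constant, so the same lower bound holds for the original measure.

To pass $1/4$ at the leaves, we show that a sum of prime majorants of level slightly above $N^{1/2}$ is concentrated near its mean. This uses the bound of Duke, Friedlander and Iwaniec \cite{DFI} for Kloosterman fractions. The use of such bounds for the variance of sieve weights was suggested in \cite[Chapter 6]{FI}; see also Matom\"aki \cite{Mat} and Walker \cite{Wal}. The only other deep input is the Bombieri--Vinogradov theorem.

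\begin{notation}
The letter $p$ denotes a prime, $\mu$ is the M\"obius function, $\tau$ is the divisor function and $\varphi$ is Euler's function. We put $\ee(t)=e^{2\pi it}$ and $[r]=\{1,\dots,r\}$. The symbol $o(1)$ refers to $N\to\infty$ with all tuples, smooth functions and other parameters fixed. Implied constants may depend on these fixed data.
\end{notation}

\section{The sieve weights}\label{sieve}

\subsection{Preliminaries}\label{prelim}
Throughout, $\eta=10^{-4}$. Fix a set $\cH$ of $M\ge2$ non-negative integers which omits a residue class modulo each prime $p\le 2M$. Put
\[
h^*=\max\cH,\qquad P=\prod_{p\le 2M}p,
\]
and let $N$ tend to infinity through multiples of $P$. We define
\[
L_t^+(n)=n+t,\qquad L_t^-(n)=N-n-t,\qquad \cL=\{L_h^+,L_h^-:h\in\cH\},\qquad \Delta=\prod_{|j|\le h^*}(N+j),
\]
and we call $\pm$ the sign of the form $L_t^\pm$. The second property in the next lemma is the usual device for making primes consecutive.

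\begin{lemma}\label{Wlemma}
For large $N$ there are a squarefree integer $W\le(\log N)^{O(1)}$, divisible by every prime $p\le \log\log\log N$, and a class $b \bmod W$ such that
\begin{itemize}
\item[(i)] $(L(b),W)=1$ for all $L\in\cL$;
\item[(ii)] $(L_t^\pm(b),W)>1$ for both signs and all integers $t\in[0,h^*]\setminus\cH$.
\end{itemize}
\end{lemma}

\begin{proof}
For every prime $p$ there is a class modulo $p$ at which no form of $\cL$ vanishes. For $p>2M$ this is clear, and for $p\le 2M$ it holds because $L_h^-\equiv-L_h^+ \pmod p$. Choose $b$ in such a class for each $p\le\log\log\log N$.

The integer $\Delta$ has $O(\log N)$ prime factors. We may therefore assign to the $O(1)$ forms $L_t^\pm$ in (ii) distinct primes $p\in(\log N,(\log N)^2]$ not dividing $\Delta$. For each of them take $b\bmod p$ to be the root of the corresponding form. Every $L(b)$ with $L\in\cL$ is then congruent to $\pm(h-t)$ or $N\pm(h-t)$ for some $h\in\cH$, so it is non-zero modulo $p$. Let $W$ be the product of all the primes used.
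\end{proof}

Fix a smooth $\Phi\ge0$, supported on $[1/3,2/3]$, with $\int\Phi=1$, and write
\[
\sump_n F(n)=\sum_{n\equiv b\ (W)}\Phi(n/N)F(n).
\]
For large $N$, all the values $L_t^\pm(n)$ with $0\le t\le h^*$ that occur in this sum lie in $[N/4,3N/4]$.

For a real function $f\in C_c^\infty(\R)$ let $s(f)$ be the least $s\ge0$ such that $f$ vanishes on $(s,\infty)$. For positive integers $x$ put
\[
\Lambda_f(x)=\sum_{d\mid x}\mu(d)f\Big(\frac{\log d}{\log N}\Big),\qquad
Q(x)=\#\{p\mid x: N^{1/4}<p\le N^{1/4+\eta/2}\}.
\]
A \emph{plain monomial} is an expression $\Theta=\Lambda_{f_1}\cdots\Lambda_{f_r}$, where $r\ge1$ and the $f_j$ are fixed functions with $s(f_j)\le1/4$. Its \emph{level} is $s(\Theta)=\sum_j s(f_j)$. Its \emph{sieve factor} (compare \cite[Appendix D]{GT}) is
\begin{equation}\label{cdef}
c(\Theta)=\frac1{(2\pi i)^r}\int_{(1)}\!\cdots\!\int_{(1)}\kappa_r(z)\prod_{j=1}^r\widetilde f_j(z_j)\,dz_j,
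\qquad \kappa_r(z)=\prod_{\emptyset\ne E\subset[r]}z_E^{(-1)^{|E|+1}}.
\end{equation}
Here $z_E=\sum_{j\in E}z_j$ and $\widetilde f(z)=\int_\R f(t)e^{zt}\,dt$, so that
\begin{equation}\label{inversion}
f(t)=\frac1{2\pi i}\int_{(1)}\widetilde f(z)e^{-zt}\,dz .
\end{equation}
The functions $\widetilde f_j$ are entire and decay rapidly in vertical strips. The lines of integration in \eqref{cdef} may thus be moved to any positive abscissae. Since $\kappa_2(z)=z_1z_2\int_0^\infty e^{-(z_1+z_2)t}dt$, we have
\begin{equation}\label{ctwo}
c(\Lambda_f\Lambda_g)=\int_0^\infty f'(t)g'(t)\,dt .
\end{equation}
A \emph{monomial} is an expression $\Theta$ or $Q\Theta$, where $\Theta$ is a plain monomial. We set
\[
s(Q\Theta)=s(\Theta)+\tfrac14+\tfrac\eta2,\qquad c(Q\Theta)=q_0\,c(\Theta),\qquad q_0=\log(1+2\eta),
\]
and extend $c$ linearly to formal linear combinations of monomials.

Let $r_p$ be the number of roots of $\prod_{L\in\cL}L$ modulo $p$, and put
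\[
B=\frac{\varphi(W)}W\log N,\qquad
\mathfrak S=\prod_{p\nmid W}\Big(1-\frac{r_p}p\Big)\Big(1-\frac1p\Big)^{-2M},\qquad
\beta(N)=\frac{\mathfrak S N}{WB^{2M}} .
\]
As $r_p\le 2M$, we have $\mathfrak S\gg1$ and hence $\beta(N)\gg N(\log N)^{-O(1)}$. The following lemma contains all the arithmetic information that we need. It is proved in the appendix.

\begin{lemma}\label{asymp}
Let a monomial $\Theta_L$ be given for each $L\in\cL$.
\begin{itemize}
\item[(a)] If all the $\Theta_L$ are plain and $\sum_L s(\Theta_L)<1$, then
\begin{equation}\label{asympeq}
\sump_n\prod_{L\in\cL}\Theta_L(L(n))=\Big(\prod_{L\in\cL}c(\Theta_L)+o(1)\Big)\beta(N).
\end{equation}
\item[(b)] Let $L_0\in\cL$. If the $\Theta_L$ with $L\ne L_0$ are plain and $\sum_{L\ne L_0}s(\Theta_L)<1/2$, then
\[
\sump_n1_{\cP}(L_0(n))\prod_{L\ne L_0}\Theta_L(L(n))=\Big(\prod_{L\ne L_0}c(\Theta_L)+o(1)\Big)\beta(N).
\]
\item[(c)] Let $L_1,L_2\in\cL$ be distinct forms of the same sign. Suppose that $\Theta_{L_1}$ and $\Theta_{L_2}$ each have level at most $1/2+\eta$, and that the remaining $\Theta_L$ are plain, with total level at most $\eta$. Then \eqref{asympeq} holds.
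\end{itemize}
\end{lemma}

\subsection{Moments of a Maynard--Tao weight}\label{blocks}
We shall multiply a Maynard--Tao weight, in which each form carries very short divisor sums, by much longer divisor sums. The next lemma says that the short sums then behave like constants.

\begin{lemma}\label{scaling}
Let $f,g\in C_c^\infty(\R)$ be real and let $G$ be a monomial. Then
\[
\lim_{k\to\infty}c\big(\Lambda_{f(k\,\cdot)}\Lambda_{g(k\,\cdot)}G\big)=f(0)g(0)\,c(G).
\]
\end{lemma}

\begin{proof}
We may assume that $G$ is plain, with $r\ge1$ factors and integration variables $y_1,\dots,y_r$. The transform of $f(k\,\cdot)$ is $k^{-1}\widetilde f(z/k)$. Move the first two lines of integration in \eqref{cdef} to the abscissa $k$ and rescale. This gives the integral which defines $c(\Lambda_f\Lambda_gG)$, except that its kernel is replaced by
\[
\kappa_{r+2}(kz_1,kz_2,y)=\kappa_r(y)\frac{R_k(z_1)R_k(z_2)}{R_k(z_1+z_2)},\qquad
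R_k(z)=\prod_{E\subset[r]}\Big(z+\frac{y_E}k\Big)^{(-1)^{|E|}} .
\]
The powers of $k$ have cancelled because $\sum_{E\subset[r]}(-1)^{|E|}=0$. For the same reason $R_k(z)\to1$ pointwise. Each number $z+y_E/k$ that occurs has real part at least $1$, so the kernel is bounded by a polynomial in the $|z_j|$ and $|y_j|$, uniformly in $k\ge1$. The lemma follows from dominated convergence and \eqref{inversion}.
\end{proof}

Our weight is a discretised form of the one in \cite{May} and \cite{Poly}. Fix once and for all a real $f\in C_c^\infty(\R)$ which equals a constant $\gamma>0$ on $[0,1/2]$, vanishes on $[1,\infty)$, and satisfies $\int_0^\infty f'(t)^2dt=1$. Given $\varepsilon\in(0,1/4)$ and integers $I\ge1$ and $k\ge 2^I$, define for $i\in[I]$
\[
\pi_i=\frac{2^{-i}}{1-2^{-I}},\qquad \rho=\frac{\varepsilon}{2kI},\qquad a_i=\frac{\rho}{\pi_i},\qquad f_i(t)=\rho^{1/2}f(t/a_i).
\]
Then $s(f_i)\le a_i\le\varepsilon$. On $[0,\infty)$ the derivative $f_i'$ is supported in $[a_i/2,a_i]$, and $a_{i+1}=2a_i$. Hence \eqref{ctwo} gives
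\begin{equation}\label{orth}
c(\Lambda_{f_i}\Lambda_{f_j})=\pi_i1_{i=j}.
\end{equation}
To a \emph{block} $\cB=\{L_1,\dots,L_k\}\subset\cL$ with parameters $(\varepsilon,I)$ we attach the weight
\[
w_{\cB}(n)=\sum_{\mathbf i\in\cI}\prod_{l=1}^k\Lambda_{f_{i_l}}(L_l(n)),\qquad
\cI=\Big\{\mathbf i\in[I]^k:\sum_{l=1}^ka_{i_l}\le\varepsilon\Big\}.
\]
Thus $w_{\cB}^2$ is a finite sum of products of plain monomials, and each product has total level at most $2\varepsilon$.

By a \emph{test function} we mean either $1_{\cP}$ or a linear combination of monomials. We put $c(1_{\cP})=1$ and
\[
c_G(i,j)=\begin{cases}f_i(0)f_j(0)&\text{if }G=1_{\cP},\\ c(\Lambda_{f_i}\Lambda_{f_j}G)&\text{otherwise.}\end{cases}
\]
For test functions $G_1,\dots,G_r$, where $0\le r\le k$, define
\begin{gather*}
J(G_1,\dots,G_r)=\sum_{\mathbf i,\mathbf j\in\cI}\ \prod_{l\le r}c_{G_l}(i_l,j_l)\prod_{r<l\le k}c(\Lambda_{f_{i_l}}\Lambda_{f_{j_l}}),\\
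\langle G_1,\dots,G_r\rangle=J(G_1,\dots,G_r)/J(\emptyset).
\end{gather*}
These numbers depend only on $\varepsilon$, $I$, $k$ and the test functions. They do not depend on $\cH$ or $N$.

\begin{lemma}[Moment estimate]\label{moments}
Fix $\varepsilon$, $I$ and test functions $G_1,\dots,G_r$, and put $\lambda=\gamma^2\varepsilon I/2$. As $k\to\infty$ we have $J(\emptyset)\to1$ and
\[
k^r\langle G_1,\dots,G_r\rangle\longrightarrow\lambda^r c(G_1)\cdots c(G_r).
\]
\end{lemma}

\begin{proof}
Fix $i_l$ and $j_l$ for $l\le r$. By \eqref{orth}, the sum over the remaining indices in $J$ is the probability that
\[
\sum_{r<l\le k}a_{i_l}\le\varepsilon-\max\Big(\sum_{l\le r}a_{i_l},\sum_{l\le r}a_{j_l}\Big),
\]
where the $i_l$ with $l>r$ are independent with law $(\pi_i)$. The right side is $\varepsilon-O(1/k)$. The numbers $ka_i$ do not depend on $k$, and $\sum_i\pi_ika_i=\varepsilon/2$. By the law of large numbers the probability tends to $1$.

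Next, $f_i(t)=\rho^{1/2}F_i(kt)$, where $F_i(t)=f(2I\pi_it/\varepsilon)$ does not depend on $k$. Therefore
\[
k\,c_G(i,j)\longrightarrow\frac{\varepsilon\gamma^2}{2I}c(G)=\frac{\lambda}{I^2}c(G).
\]
This is immediate for $G=1_{\cP}$, and follows from Lemma \ref{scaling} otherwise. It remains to sum over the $I^{2r}$ choices of the fixed indices.
\end{proof}

Now suppose that $\cL$ is partitioned into blocks, each with its own parameters and with $J(\emptyset)>0$, and that $2\sum_{\cB}\varepsilon_{\cB}<1$. Define
\begin{equation}\label{measure}
\nu(n)=\prod_{\cB}w_{\cB}(n)^2,\qquad \E F=\sump_nF(n)\nu(n)\Big/\sump_n\nu(n).
\end{equation}
For large $N$ the denominator is positive, by Lemma \ref{asymp}(a). We write $\Prob$ for the corresponding probability measure.

Attach test functions $G_L$ to the forms in some subset $\cL_0\subset\cL$, and expand $\nu(n)\prod_{L\in\cL_0}G_L(L(n))$. If $G_L=1_{\cP}$, we may replace each $\Lambda_{f_i}(L(n))$ by $f_i(0)$. Provided that Lemma \ref{asymp} applies to every term of the expansion, we obtain
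\begin{equation}\label{factor}
\lim_{N\to\infty}\E\prod_{L\in\cL_0}G_L(L(n))=\prod_{\cB}\big\langle (G_L)_{L\in\cL_0\cap\cB}\big\rangle_{\cB}.
\end{equation}
Blocks which do not meet $\cL_0$ contribute a factor $1$.

\subsection{Two majorants for the primes}
We need one majorant $T$ for the roots and another majorant $S$ for the leaves. The level of $S$ exceeds $1/2$. It is constructed so that $S^2$ is nevertheless dominated by monomials of level less than $1$.

\begin{lemma}\label{majorants}
There are $\delta\in(0,\eta/4]$, a plain monomial $T$, and linear combinations of monomials $S$ and $S^*$ with the following properties.
\begin{itemize}
\item[(i)] We have $s(T)\le1/2-2\delta$. The monomials in $S$ have level at most $1/2+3\eta/4$. Those in $S^*$ are plain and have level at most $1-4\delta$.
\item[(ii)] For large $N$ and integers $x\in[N/4,N]$ we have $T(x)\ge0$, $S(x)\ge0$ and $S(x)^2\le S^*(x)$. If $x$ is also prime, then $T(x)=S(x)=1$.
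\item[(iii)] The numbers $A=c(T)$ and $A'=c(S)$ are positive, and $\dfrac1A+\dfrac1{A'}>\dfrac12$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a real $\psi\in C_c^\infty(\R)$ with $s(\psi)\le\eta/4$ and $\psi(0)>0$. After multiplying $\psi$ by a small positive constant, we may assume that
\[
\sigma:=q_0\Big(8\psi(0)-3\int_0^\infty\psi'(t)^2dt\Big)\in(0,1).
\]
For a real $\chi\in C_c^\infty(\R)$ with $\chi(0)=1$ and $s(\chi)<1/4$, put
\[
T=\Lambda_\chi^2,\qquad S=\Lambda_\chi^2-2Q\Lambda_\chi\Lambda_\psi+3Q\Lambda_\psi^2,\qquad S^*=8\Lambda_\chi^4+648\Lambda_\psi^4.
\]
For $x\le N$ we have $0\le Q(x)\le3$, and so
\[
(\Lambda_\chi-Q\Lambda_\psi)^2\le S\le(|\Lambda_\chi|+3|\Lambda_\psi|)^2.
\]
At a prime $x\ge N/4$ we have $Q(x)=0$ and $\Lambda_\chi(x)=1$. This proves (ii). By \eqref{ctwo},
\[
A=\int_0^\infty\chi'(t)^2dt,\qquad A'=A-2q_0\int_0^\infty\chi'(t)\psi'(t)\,dt+3q_0\int_0^\infty\psi'(t)^2dt.
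\]
We can let $\chi'$ tend to $-4\cdot1_{[0,1/4]}$ in $L^2(0,\infty)$ while keeping the constraints on $\chi$. Then $A\to4$ and $A'\to4-\sigma$, so (iii) holds for a suitable $\chi$. Finally, (i) holds with $\delta=\min(\eta/4,\,1/4-s(\chi))$.
\end{proof}

We fix $\delta,T,S,S^*$ for the rest of the paper.

\section{Goldbach gaps versus prime gaps}\label{proofs}

The theorems are consequences of the following proposition.

\begin{proposition}\label{stars}
There are absolute constants $m$ and $k$ with the following property. Let $U$ be a set of $m$ non-negative integers and $V$ a set of $k$ positive integers. Suppose that $\cH=U+(\{0\}\cup V)$ has $M=m(k+1)$ elements and omits a class modulo each prime $p\le2M$. Let $N$ be a sufficiently large multiple of $P$, and put
\[
\mathcal N=\{n\in[N/3,2N/3]:n\equiv b\ (\mathrm{mod}\ W)\}.
\]
Then there is a probability measure $\Prob$ on $\mathcal N$ for which the following holds for each of the two signs. If
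\begin{equation}\label{nopair}
\text{there are no $n\in\mathcal N$, $u\in U$, $v\in V$ with $L^\pm_u(n)$ and $L^\pm_{u+v}(n)$ both prime,}
\end{equation}
then the event
\[
\Omega^\pm=\{n\in\mathcal N: L_h^\pm(n)\text{ is prime for some }h\in\cH\}
\]
satisfies $\Prob(\Omega^\pm)>1/2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{local}]
Take $m,k$ from Proposition \ref{stars}, so that $M$ and $P$ are also absolute constants. Put $K=kP$ and $C=(m+1)P$. By the pigeonhole principle, $\cA$ has a subset $V$ of size $k$ lying in one class modulo $P$. Let
\[
U=\{jPD:0\le j<m\},\qquad \cH=U+(\{0\}\cup V).
\]
The elements of $U$ are more than $D$ apart, so $|\cH|=M$. Also $h^*\le mPD$. The set $\cH$ occupies one class modulo $2$, and at most two classes modulo each odd prime dividing $P$. Thus the proposition applies to $\cH$.

Given a large integer $N$, let $N'$ be a multiple of $P$ with $|N-N'|<P$. We use the proposition with $N'$ in place of $N$. All the numbers $L_t^\pm(n)$ with $n\in\mathcal N$ and $0\le t\le h^*$ lie in $[N/4,3N/4]$.

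Suppose first that \eqref{nopair} fails for one of the signs, for some $n$ and $u$. Let $v\in V$ be least such that $L_{u+v}^\pm(n)$ is prime. The integers strictly between the primes $L^\pm_u(n)$ and $L^\pm_{u+v}(n)$ are the $L^\pm_t(n)$ with $u<t<u+v$. If $t\in\cH$, then $t-u\in V$, and $L_t^\pm(n)$ is composite by the minimality of $v$. If $t\notin\cH$, then $L_t^\pm(n)$ exceeds $W$ and is composite by Lemma \ref{Wlemma}(ii). So the two primes are consecutive, and (ii) holds.

Otherwise \eqref{nopair} holds for both signs. Then $\Prob(\Omega^+)+\Prob(\Omega^-)>1$, and some $n$ lies in both events. There are then $h,h'\in\cH$ for which $n+h$ and $N'-n-h'$ are prime. Their sum $N'+h-h'$ is a Goldbach number within $P+mPD\le CD$ of $N$, and (i) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If (ii) is false, let $\cA$ consist of $K+1$ positive even numbers outside $\cD^*$. Only finitely many gaps between consecutive primes belong to $\cA$. By Theorem \ref{local}, every large integer is within $C\max\cA$ of a Goldbach number.
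\end{proof}

It remains to construct the measure.

\begin{proof}[Proof of Proposition \ref{stars}]
By Lemma \ref{majorants}(iii) we can fix $\vartheta\in(0,1)$ with
\begin{equation}\label{theta}
(1-\vartheta)^2\Big(\frac1A+\frac1{A'}\Big)-2\vartheta>\frac12.
\end{equation}
For each sign, partition the forms of that sign into
\begin{itemize}
\item the \emph{root block} $\{L^\pm_u:u\in U\}$, with parameters $(\delta/8,\,I_1)$;
\item the $m$ \emph{leaf blocks} $\{L^\pm_{u+v}:v\in V\}$, $u\in U$, with parameters $(\delta/(8m),\,I_2)$.
\end{itemize}
The corresponding values of $\lambda$ in Lemma \ref{moments} are
\[
\lambda_1=\frac{\gamma^2\delta I_1}{16},\qquad\lambda_2=\frac{\gamma^2\delta I_2}{16m}.
\]
We shall choose $I_1,m,I_2,k$ in this order, without reference to $U$ or $V$. Let $\Prob$ be the measure given by \eqref{measure}. Each term of $\nu$ has total level at most
\[
2\Big(\frac{2\delta}8+m\cdot\frac{2\delta}{8m}\Big)=\delta .
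\]

Fix a sign and drop it from the notation. Consider the random variables
\begin{gather*}
T_u=T(L_u(n)),\qquad X=\sum_{u\in U}1_{\cP}(L_u(n)),\qquad Y=\sum_{u\in U}T_u,\\
X_u=\sum_{v\in V}1_{\cP}(L_{u+v}(n)),\qquad Y_u=\sum_{v\in V}S(L_{u+v}(n)).
\end{gather*}
By Lemma \ref{majorants}(i), formula \eqref{factor} is valid for each of the following products.
\begin{itemize}
\item For $T_u$, $T_u^2$, $T_uT_{u'}$ and $S^*(L_{u+v})$, the total level including $\nu$ is at most $1-3\delta$. Lemma \ref{asymp}(a) applies.
\item For $1_{\cP}(L_u)$ and $T_u1_{\cP}(L_{u+v})$, the total level is at most $1/2-\delta$. Lemma \ref{asymp}(b) applies.
\item For $S(L_{u+v})$ and $S(L_{u+v})S(L_{u+v'})$ with $v\ne v'$, each of the forms $L_{u+v}$, $L_{u+v'}$ carries level at most $1/2+3\eta/4+\delta\le1/2+\eta$. The other forms carry at most $\delta$ in total. Lemma \ref{asymp}(c) applies.
\end{itemize}

\medskip\noindent{\bf The roots.} Write $\langle\cdot\rangle_1$ for the averages attached to a root block. As $N\to\infty$,
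\[
\E X\to m\langle1_{\cP}\rangle_1,\qquad \E Y\to m\langle T\rangle_1,\qquad
\E Y^2\to m(m-1)\langle T,T\rangle_1+m\langle T^2\rangle_1 .
\]
These limits do not depend on $I_2$ or $k$. By Lemma \ref{moments}, as $m\to\infty$ with $I_1$ fixed they tend respectively to
\[
\lambda_1,\qquad A\lambda_1,\qquad A^2\lambda_1^2+c(T^2)\lambda_1 .
\]
Choose $I_1$ so that $c(T^2)/(A^2\lambda_1)<\vartheta^2$, and then choose $m$ sufficiently large. We obtain $\langle T\rangle_1>0$ and, for all large $N$,
\begin{equation}\label{rootest}
\E X\ge(1-\vartheta)\lambda_1,\qquad \E\Big(\frac{Y}{A\lambda_1}-1\Big)^2\le\vartheta^2 .
\end{equation}
In particular $\E Y\ge(1-\vartheta)A\lambda_1$. The number $\Gamma=1+m\langle T^2\rangle_1^{1/2}/(A\lambda_1)$ is now fixed, and for large $N$
\begin{equation}\label{Gamma}
\sum_{u\in U}(\E T_u^2)^{1/2}\le\Gamma A\lambda_1 .
\end{equation}

\medskip\noindent{\bf The leaves.} Write $\langle\cdot\rangle_2$ for the averages attached to a leaf block. Using $S^2\le S^*$ for the diagonal terms of $Y_u^2$, we find that as $N\to\infty$
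\begin{gather*}
\E T_u\to\langle T\rangle_1,\qquad \E T_uX_u\to\langle T\rangle_1\cdot k\langle1_{\cP}\rangle_2,\qquad \E Y_u\to k\langle S\rangle_2,\\
\limsup_{N\to\infty}\E Y_u^2\le k(k-1)\langle S,S\rangle_2+k\langle S^*\rangle_2 .
\end{gather*}
Let $k\to\infty$ with $I_2$ fixed. By Lemma \ref{moments}, $k\langle1_{\cP}\rangle_2\to\lambda_2$ and $k\langle S\rangle_2\to A'\lambda_2$, while the last bound tends to $(A'\lambda_2)^2+c(S^*)\lambda_2$. Choose $I_2$ so that $c(S^*)/(A'^2\lambda_2)<(\vartheta/\Gamma)^2$, and then choose $k$ sufficiently large. For all large $N$ and all $u\in U$ we then have
\begin{equation}\label{leafest}
\E T_uX_u\ge(1-\vartheta)\lambda_2\,\E T_u,\qquad \E\Big(\frac{Y_u}{A'\lambda_2}-1\Big)^2\le\Big(\frac\vartheta\Gamma\Big)^2 .
\end{equation}
All the parameters are now absolute constants. They are the same for both signs.

\medskip\noindent{\bf Combining roots and leaves.} Assume \eqref{nopair}. We claim that for all $n\in\mathcal N$ and $u\in U$,
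\begin{equation}\label{key}
1_{\cP}(L_u(n))+\frac{T_uX_u}{A'\lambda_2}\le T_u1_\Omega+T_u\Big|\frac{Y_u}{A'\lambda_2}-1\Big| .
\end{equation}
If $L_u(n)$ is prime, then $X_u=0$ by \eqref{nopair}, while $T_u=1$ and $n\in\Omega$. If $L_u(n)$ is composite and $X_u=0$, the left side vanishes. If $L_u(n)$ is composite and $X_u>0$, then $n\in\Omega$, and \eqref{key} follows from $X_u\le Y_u$ and $T_u\ge0$. This proves the claim.

Sum \eqref{key} over $u$, take expectations and divide by $A\lambda_1$. By \eqref{rootest} and \eqref{leafest}, the left side becomes at least
\[
\frac{1-\vartheta}A+\frac{1-\vartheta}{A'}\cdot\frac{\E Y}{A\lambda_1}\ge(1-\vartheta)^2\Big(\frac1A+\frac1{A'}\Big).
\]
By the Cauchy--Schwarz inequality and \eqref{rootest}--\eqref{leafest}, the right side becomes at most
\[
\E\Big(1_\Omega\frac Y{A\lambda_1}\Big)+\frac1{A\lambda_1}\sum_{u\in U}(\E T_u^2)^{1/2}\cdot\frac\vartheta\Gamma\le\Prob(\Omega)+2\vartheta .
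\]
Now \eqref{theta} gives $\Prob(\Omega)>1/2$.
\end{proof}

\begin{remark}\label{limits}
The constants $K$ and $C$ are determined by finitely many of the integrals \eqref{cdef}. They are very large and we have not computed them. The argument needs each leaf block to contain many primes on average. This forces $k$ to be large, and it is the reason why a single exception to de Polignac's conjecture is not enough for our method. The bound obtained in Theorem \ref{main}(i) depends on the size of the exceptions: if $D$ is the $(K+1)$-st positive even number outside $\cD^*$, then $g_{n+1}-g_n\le 2CD+1$ for large $n$.
\end{remark}

\appendix
\section{Proof of Lemma \ref{asymp}}

\subsection*{The main terms}
We follow the Fourier-analytic method of \cite[Appendix D]{GT} and \cite{Poly}. As in the appendix of \cite{Ben}, the large primes dividing $\Delta$ have to be treated separately. No condition on the total level is used in this subsection.

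Let $\cL'=\cL$ in cases (a) and (c), and $\cL'=\cL\setminus\{L_0\}$ in case (b). Suppose for now that all the monomials are plain. Write $\Theta_L=\prod_{j\in\mathcal J_L}\Lambda_{f_j}$, where the index sets $\mathcal J_L$, $L\in\cL'$, are disjoint and non-empty, with union $\mathcal J$. By Lemma \ref{Wlemma}(i), only divisors coprime to $W$ occur when the monomials are expanded.

Let $\mathbf d=(d_j)_{j\in\mathcal J}$ be a tuple of squarefree integers coprime to $W$, with least common multiple $[\mathbf d]$. The forms have leading coefficient $\pm1$, so the conditions
\begin{equation}\label{system}
d_j\mid L(n)\qquad(L\in\cL',\ j\in\mathcal J_L)
\end{equation}
define at most one class modulo $[\mathbf d]$. In cases (a) and (c), let $\varrho(\mathbf d)$ be the proportion of classes $n \bmod[\mathbf d]$ which satisfy \eqref{system}. In case (b), let it be the proportion among the classes with $(L_0(n),[\mathbf d])=1$. We shall prove that
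\begin{equation}\label{mainterm}
\mathcal M:=\sum_{\mathbf d}\varrho(\mathbf d)\prod_{j\in\mathcal J}\mu(d_j)f_j\Big(\frac{\log d_j}{\log N}\Big)
=\Big(\prod_{L\in\cL'}c(\Theta_L)+o(1)\Big)\mathfrak SB^{-|\cL'|}.
\end{equation}

Insert \eqref{inversion} and put $s_j=z_j/\log N$. The Chinese remainder theorem gives
\begin{equation}\label{euler}
\mathcal M=\frac1{(2\pi i)^{|\mathcal J|}}\int_{(1)}\!\cdots\!\int_{(1)}\prod_{p\nmid W}F_p(s)\prod_{j\in\mathcal J}\widetilde f_j(z_j)\,dz_j .
\end{equation}
Here $F_p(s)$ is the average of
\[
\prod_{\substack{L\in\cL'\\ p\mid L(n)}}\ \prod_{j\in\mathcal J_L}(1-p^{-s_j})
\]
over all $n\bmod p$, or in case (b) over those with $p\nmid L_0(n)$. The underlying Dirichlet series is bounded absolutely by $\prod_p(1+O(p^{-1-1/\log N}))\ll(\log N)^{O(1)}$. This justifies \eqref{euler}. Together with the rapid decay of the $\widetilde f_j$, it also allows us to restrict the integral to $|\mathrm{Im}\,z_j|\le\sqrt{\log N}$, with an error smaller than any fixed power of $1/\log N$. In this range $\|s\|\ll(\log N)^{-1/2}$.

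We compare $F_p$ with
\[
Z_p(s)=\prod_{L\in\cL'}\ \prod_{\emptyset\ne E\subset\mathcal J_L}(1-p^{-1-s_E})^{(-1)^{|E|+1}} .
\]
We have $Z_p(0)=(1-1/p)^{|\cL'|}$. Also $F_p(0)=(p-r_p)/p$ in cases (a) and (c), and $F_p(0)=(p-r_p)/(p-1)$ in case (b). So in every case
\[
\prod_{p\nmid W}\frac{F_p(0)}{Z_p(0)}=\mathfrak S.
\]
Recall that every $p\nmid W$ exceeds $\log\log\log N$, and hence exceeds $h^*$ for large $N$.

\smallskip\noindent{\bf Case I: $p\nmid W\Delta$.} The $2M$ forms have distinct roots modulo $p$. Uniformly for $\mathrm{Re}\,s_j\ge0$, both $F_p(s)$ and $Z_p(s)$ are therefore equal to
\[
1+\sum_{L\in\cL'}\ \sum_{\emptyset\ne E\subset\mathcal J_L}(-1)^{|E|}p^{-1-s_E}+O(p^{-2}).
\]
The product of $F_p/Z_p$ over these primes is $1+o(1)$, both at $s$ and at $0$.

\smallskip\noindent{\bf Case II: $p\mid\Delta$ and $p\nmid W$.} For $\mathrm{Re}\,s_j\ge0$, both $F_p$ and $Z_p$ are $1+O(1/p)$, and their first derivatives are $O(\log p/p)$. Thus
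\[
\frac{F_p(s)}{Z_p(s)}=\frac{F_p(0)}{Z_p(0)}\Big(1+O\Big(\frac{\|s\|\log p}p\Big)\Big).
\]
Since $W\Delta\le N^{O(1)}$, we have $\sum_{p\mid W\Delta}(\log p)/p\ll\log\log N$. The product of the error factors is therefore $1+o(1)$.

\smallskip
It follows that $\prod_{p\nmid W}F_p(s)=(1+o(1))\mathfrak S\prod_{p\nmid W}Z_p(s)$. The same bound for $\sum_{p\mid W}(\log p)/p$, together with the pole of $\zeta$, gives
\[
\prod_{p\nmid W}(1-p^{-1-s_E})=\frac1{\zeta(1+s_E)}\prod_{p\mid W}(1-p^{-1-s_E})^{-1}=(1+o(1))\frac{z_E}B .
\]
Hence, uniformly in the restricted range,
\[
\prod_{p\nmid W}F_p(s)=(1+o(1))\,\mathfrak SB^{-|\cL'|}\prod_{L\in\cL'}\kappa_{|\mathcal J_L|}\big((z_j)_{j\in\mathcal J_L}\big).
\]
The kernels grow at most polynomially. We may therefore integrate the error term and restore the full range of integration, which proves \eqref{mainterm}.

\subsection*{Sums of level below $1$}
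The sum of $\Phi(n/N)$ over a class modulo $q$ is $N/q+O(1)$. In case (a) the number of contributing tuples $\mathbf d$ is $O(N^{s_0})$, where $s_0=\sum_Ls(\Theta_L)<1$. The sum in \eqref{asympeq} is therefore $(N/W)\mathcal M+O(N^{s_0})$, and (a) follows from \eqref{mainterm}.

\subsection*{Sums containing a prime}
Put
\[
\mathcal E(q)=\max_{2\le y\le N}\max_{(a,q)=1}\Big|\pi(y;q,a)-\frac{\mathrm{li}(y)}{\varphi(q)}\Big|,\qquad
N_1=\int\frac{\Phi(t/N)}{\log L_0(t)}\,dt\sim\frac N{\log N}.
\]
In case (b), the contributing tuples satisfy $W[\mathbf d]\le N^{s_1}$ for some fixed $s_1<1/2$. If \eqref{system} is insoluble, or forces $(L_0(n),[\mathbf d])>1$, then no prime values of $L_0(n)$ occur and $\varrho(\mathbf d)=0$. Otherwise $L_0(n)$ runs over a reduced class modulo $W[\mathbf d]$, and $\varrho(\mathbf d)=1/\varphi([\mathbf d])$. By partial summation, the sum in (b) is
\[
\frac{N_1}{\varphi(W)}\mathcal M+O\Big(\sum_{q\le N^{s_1}}\tau(q)^{O(1)}\mathcal E(q)\Big).
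\]
The Bombieri--Vinogradov theorem states that $\sum_{q\le N^{s_1}}\mathcal E(q)\ll_R N(\log N)^{-R}$ for every $R$. By the Cauchy--Schwarz inequality and the trivial bound $\mathcal E(q)\ll N/\varphi(q)$, the same estimate holds with the factor $\tau(q)^{O(1)}$ present. Since $N_1/\varphi(W)\sim N/(WB)$, part (b) follows from \eqref{mainterm}.

\subsection*{Sums of level beyond $1$}
We use the following estimate from \cite{DFI}. It has been sharpened by Bettin and Chandee \cite{BC}, but any power saving is enough here.

\begin{theorem}[Duke--Friedlander--Iwaniec]\label{DFIthm}
Let $(\alpha_x)$ and $(\beta_y)$ be complex sequences supported on $[X/2,X]$ and $[Y/2,Y]$, and let $a$ be a non-zero integer. For every $\epsilon>0$,
\[
\sum_{(x,y)=1}\alpha_x\beta_y\,\ee\Big(\frac{a\overline x}y\Big)\ll_\epsilon\|\alpha\|_2\|\beta\|_2\,(|a|+XY)^{3/8}(X+Y)^{11/48+\epsilon},
\]
where $\overline x$ is the inverse of $x$ modulo $y$.
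\end{theorem}

\begin{lemma}\label{kloost}
Fix an integer $h\ne0$. Let $\Psi$ be smooth and supported on $[1/4,3/4]$, with $\Psi^{(j)}\ll_j1$ for all $j\ge0$. Let $\alpha_1,\alpha_2$ be sequences bounded by $N^{o(1)}$ and supported on squarefree integers $d\le N^{1/2+\eta}$ coprime to $h$. Then, uniformly for $q\le N^{2\eta}$ and all integers $a$,
\[
\sum_{d_1,d_2}\alpha_1(d_1)\alpha_2(d_2)\Bigg(\sum_{\substack{x\equiv a\ (q)\\ d_1\mid x,\ d_2\mid x+h}}\Psi\Big(\frac xN\Big)-\omega(d_1,d_2)N\int\Psi\Bigg)\ll N^{95/96+9\eta+o(1)},
\]
where $\omega(d_1,d_2)$ is the density of the integers $x$ satisfying the three congruences.
\end{lemma}

\begin{proof}
Fix the values of $(d_1,q)$ and $(d_2,q)$, at the cost of a factor $\tau(q)^2$. Whether $(d_1,q)\mid x$ and $(d_2,q)\mid x+h$ is decided by $a$. As the $d_i$ are squarefree, we may divide out these factors and assume that $(d_1d_2,q)=1$. If $(d_1,d_2)>1$, the congruences are insoluble and both terms vanish. So we may assume that $(d_1,d_2)=1$. We also restrict to dyadic ranges $D_i/2<d_i\le D_i$, with $D_i\ll N^{1/2+\eta}$.

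By Poisson summation, the expression in brackets equals
\[
\sum_{\ell\ne0}\ee\Big(\frac{\ell a\,\overline{d_1d_2}}q\Big)\,\ee\Big(\frac{-\ell h\,\overline{qd_1}}{d_2}\Big)\int_0^{t_0}\Psi\Big(\frac{qd_1d_2t}N\Big)\ee(-\ell t)\,dt,\qquad t_0=\frac{3N}{qD_1D_2}.
\]
Repeated integration by parts shows that the terms with $|\ell|>\ell_0:=qD_1D_2N^{\eta-1}$ contribute $O(N^{-10})$.

In the remaining terms, split $d_1$ and $d_2$ into classes modulo $q$. This makes the first exponential independent of them. Separate the variables in $\Psi$ by Mellin inversion: for $y>0$ we have $\Psi(y)=\int_\R\Psi^*(\xi)y^{i\xi}d\xi$, with $\int|\Psi^*|\ll1$. The contribution of our dyadic ranges is then
\[
\ll1+q^2\ell_0t_0\sup\Bigg|\sum_{(qd_1,d_2)=1}\alpha_1'(d_1)\alpha_2'(d_2)\,\ee\Big(\frac{-\ell h\,\overline{qd_1}}{d_2}\Big)\Bigg| .
\]
The supremum is over $0<|\ell|\le\ell_0$ and over sequences with $|\alpha_i'|\le|\alpha_i|$ supported on the dyadic ranges. The second term is absent if $\ell_0<1$.

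Apply Theorem \ref{DFIthm} in the variables $qd_1$ and $d_2$. Since $|\ell h|\ll qD_1D_2$, the supremum is
\[
\ll N^{o(1)}(D_1D_2)^{1/2}(qD_1D_2)^{3/8}(qD_1+D_2)^{11/48}\ll qN^{\frac{95}{48}(\frac12+\eta)+o(1)}\ll qN^{95/96+2\eta}.
\]
Finally $\ell_0t_0=3N^\eta$ and $q^3\le N^{6\eta}$, which gives the stated bound.
\end{proof}

We can now prove part (c). Expand the monomials attached to the forms other than $L_1$ and $L_2$. This produces $O(N^\eta)$ terms with bounded coefficients. In each non-empty term, the variable $x=L_1(n)$ is confined to one class modulo a multiple $q$ of $W$, with $q\le WN^\eta\le N^{2\eta}$.

The forms $L_1$ and $L_2$ have the same sign, so $L_2(n)=x+h$ for a fixed $h$ with $0<|h|\le h^*$. Also $\Phi(n/N)=\Psi(x/N)$, where $\Psi$ is a translate of $\Phi$ or of its reflection and satisfies the hypotheses of Lemma \ref{kloost}. For $i=1,2$ we can write
\[
\Theta_{L_i}(L_i(n))=\sum_{d\mid L_i(n)}\alpha_i(d),\qquad \alpha_i(d)\ll\tau(d)^{O(1)}.
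\]
Here $\alpha_i$ is supported on squarefree $d\le N^{1/2+\eta}$ coprime to $W$, and hence to $h$. By Lemma \ref{kloost}, we may replace every sum over $x$ by $N$ times the corresponding density. The total error is
\[
O(N^{95/96+10\eta+o(1)})=o(\beta(N)).
\]

What remains is $N/W$ times the mean value of the periodic function $\prod_L\Theta_L(L(n))$ on the class $n\equiv b\pmod W$. If all the monomials are plain, this mean value is $\mathcal M$, and \eqref{mainterm} finishes the proof.

Suppose that one or both of $\Theta_{L_1},\Theta_{L_2}$ contain a factor $Q$. The primes counted by $Q$ exceed $W$, and they exceed every divisor $d_j\le N^{1/4}$ occurring in a factor $\Lambda_{f_j}$. By the Chinese remainder theorem, the mean value is the quantity $\mathcal M$ for the plain parts, multiplied by the mean value of the factors $Q$. With $p,p'$ running over the primes in $(N^{1/4},N^{1/4+\eta/2}]$, Mertens' theorem shows that the latter is
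\[
\sum_p\frac1p=q_0+o(1)\qquad\text{or}\qquad\sum_{p\ne p'}\frac1{pp'}=q_0^2+o(1),
\]
according as there are one or two such factors. This agrees with the definition of $c(Q\Theta)$, and the proof of Lemma \ref{asymp} is complete.\qed

\end{document}
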